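# Admissible Unitary Representations of the Hamiltonian Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth irreducible unitary representations of the Hamiltonian group of a closed symplectic manifold, and of its universal cover, in which a compact connected subgroup has finite multiplicities. No bound on the multiplicities is assumed. Nontrivial examples exist only on coadjoint orbits. They are induced from 2-jets at one point, except for the functions of mean zero and for two representations on closed twisted one-forms over the 2-sphere. We also show that in every nontrivial smooth unitary representation, a Hamiltonian with a nonperiodic orbit has the whole real line as its spectrum.

## 1. Introduction.

In integrated form, Dirac's quantization rule asks for a unitary representation of the group of Hamiltonian diffeomorphisms. Examples have long been available from prequantization [11] and from the constructions in [9,18]. For reductive groups and for the Virasoro algebra, classification starts from the admissible representations, in which a compact subgroup has finite multiplicities [3,7,13]. For Hamiltonian groups the corresponding problem has, to our knowledge, remained open even for the 2-sphere with its rotations. We solve it for all closed symplectic manifolds and all compact connected subgroups, in terms of the unitary dual of the universal cover of $Sp(2n,\mathbb R)$ (Theorem 13). It suffices to assume that one multiplicity is finite and nonzero. The first step of the proof also gives a sharp obstruction to discrete energy levels (Theorem 5).

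## 2. The Hamiltonian group and its compact symmetries.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge2$. Our conventions are
$$\iota_{X_f}\omega=df,\qquad \{f,h\}=X_fh .$$
Functions are integrated against $\omega^n$, and $\langle f\rangle$ is the mean of $f$. Let $G$ be the universal cover of $\mathrm{Ham}(M)$. Its Lie algebra $\mathfrak g$ consists of the real functions of mean zero. The element $\exp f$ acts by the time-one flow of $-X_f$, and $\mathrm{Ad}(g)f=f\circ g^{-1}$.

For open $U\subset M$, let $\mathfrak g(U)$ be the space of divergences of vector fields with compact support in $U$. We shall use three elementary facts:

- $\mathfrak g(\bigcup U_j)=\sum\mathfrak g(U_j)$.
- If $U$ is connected, $\mathfrak g(U)$ contains every real $f\in C_c^\infty(U)$ of mean zero.
- $\mathfrak g(U)$ is spanned by the functions $\{p,a^2\}$, where $p$ is a coordinate of a Darboux chart inside $U$ and $a$ is real with compact support in that chart.

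**DEFINITION 1.** *A unitary representation $(\pi,\mathcal H)$ of $G$ is smooth if the space $\mathcal H^\infty$ of vectors with smooth orbit map is dense.*

All representations below are smooth, and scalar products are linear in the first variable. Put $D(f)=d\pi(f-\langle f\rangle)$, extended complex linearly. These operators preserve $\mathcal H^\infty$ and represent the Poisson bracket. For $v\in\mathcal H^\infty$ and each $m$ there are $C,r$ such that [14]
$$\|D(f_1)\cdots D(f_m)v\|\le C\prod_j\|f_j\|_{C^r}.\tag{1}$$
We give $\mathcal H^\infty$ the seminorms $v\mapsto\|D(f_1)\cdots D(f_m)v\|$, $m\ge0$. The operators $\pi(g)$ and $D(f)$ are then continuous, and orbit maps are smooth along smooth finite-dimensional families in $G$.

Let $\nu(\pi)$ be the supremum of the numbers $N$ such that $D(f_1)\cdots D(f_N)\ne0$ for some $f_i\in\mathfrak g(U_i)$ with pairwise disjoint $U_i$. The factors of such a product commute. We have $\nu(\pi)\ge1$ unless $\pi$ is trivial.

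Let $K\subset\mathrm{Ham}(M)$ be a compact connected Lie subgroup. Its universal cover $\widetilde K$ maps to $G$. If $\pi$ is irreducible, the kernel $Z$ of $\widetilde K\to K$ acts by scalars. Hence $\mathcal H$ is a direct sum of irreducible representations of $\widetilde K$, which we call $K$-types.

**DEFINITION 2.** *An irreducible representation is admissible if every $K$-type has finite multiplicity in it.*

The projection onto a type $\tau$ occurring in $\pi$ is
$$P_\tau=\pi(\psi)=\int_{\widetilde K}\psi(k)\pi(k)\,dk,\qquad \psi(k)=(\dim\tau)\,\overline{\mathrm{tr}\,\tau(k)}\,\theta(k).\tag{2}$$
Here $\theta\in C_c^\infty(\widetilde K)$ satisfies $\sum_{z\in Z}\theta(zk)=1$, and we choose it to vanish near $Z\setminus\{1\}$. In particular $P_\tau$ preserves $\mathcal H^\infty$, so a finite-dimensional isotypic space consists of smooth vectors.

## 3. Wave packets and locality.

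Nonzero tangent vectors $u_1,\dots,u_N$ at distinct points define a *dipole functional* of length $N$,
$$\zeta(f)=\sum_i df(u_i).$$
It determines the set $\{u_i\}$, and $\zeta\circ\mathrm{Ad}(g^{-1})$ corresponds to $\{g_*u_i\}$. The manifold of these $N$-tuples is connected. The action of $G$ on it is infinitesimally transitive, since 2-jets of Hamiltonians at $N$ points are arbitrary. It is therefore transitive and has continuous local sections.

**LEMMA 3.** *Let $\zeta$ have length $N\le\nu(\pi)$, and put $A(f)=D(f)-i\lambda\zeta(f)$. There are a constant $c$ and, along a sequence $\lambda\to\infty$, unit vectors $\Psi_\lambda\in\mathcal H^\infty$ such that for every $m$*
$$\|A(h_1)\cdots A(h_m)\Psi_\lambda\|=O(\lambda^{c+m/2}),\tag{3}$$
*uniformly for $h_j$ in a bounded subset of $\mathfrak g$.*

PROOF. Choose $v\in\mathcal H^\infty$ and disjoint Darboux charts with $w=\prod_iD(\{p_i,a_i^2\})v\ne0$. A partition of unity gives $a_i^2=\sum b^2$ with $O(\lambda^n)$ terms, where each $b$ is supported in a ball of radius $O(\lambda^{-1/2})$ and $\partial^\alpha b=O(\lambda^{|\alpha|/2})$. We call a function $be^{\pm i\lambda p_i}$ with these bounds a packet. We have
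$$\{be^{i\lambda p_i},be^{-i\lambda p_i}\}=i\lambda\{p_i,b^2\}.$$
Substitute this in the first argument of $(w,w)$, and move one factor from each commutator to the second argument. There are polynomially many terms, and their second arguments are polynomially bounded by (1). Hence there are packets $f_i$, centred at points $x_i$, such that
$$\Psi=D(f_1)\cdots D(f_N)v,\qquad\|\Psi\|\ge\lambda^{-c_0},$$
with $c_0$ independent of the large parameter $\lambda$.

Let $\zeta_\lambda$ be the dipole functional of the vectors $u_i=\mp X_{p_i}(x_i)$, and use it for the moment in place of $\zeta$. For $h$ in a bounded set,
$$\{h,f_i\}-i\lambda\,dh(u_i)f_i=\lambda^{1/2}f_i',$$
where $f_i'$ is a packet with the same centre and phase. Up to sign, $\|A(h_1)\cdots A(h_m)\Psi\|^2$ is the expectation in $\Psi$ of a product of $2m$ factors $A(h_j)$. Commuting them through the packets gives a bounded number of terms
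$$\lambda^{j/2}\Big(v',\ \Big(\prod_iD(f_i')\Big)^*\prod_iD(f_i)v\Big),\qquad j\le2m,$$
where the $f'_i$ are packets and $v'$ is a product of operators $D(h_l)$ applied to $v$. The vectors $v'$ are bounded. The second argument has exactly $2N$ factors, so by (1) it is $O(\lambda^{c_1})$ with $c_1$ independent of $m$. Normalizing $\Psi$ gives (3) for $\zeta_\lambda$.

Finally, pass to a subsequence on which the $u_i$ converge. Choose a convergent sequence $g_\lambda\in G$ carrying $\zeta_\lambda$ to $\zeta$, and apply $\pi(g_\lambda)$. ∎

We record two consequences. For real $f$ we have $\|A(f)\Psi_\lambda\|^m\le\|A(f)^m\Psi_\lambda\|$. Thus, uniformly on bounded sets,
$$\|A(f)\Psi_\lambda\|=O(\lambda^{1/2+\epsilon})\quad\text{for all }\epsilon>0.\tag{4}$$
Next choose $f$ with $\zeta(f)=1$ and expand $(i\lambda)^m=(D(f)-A(f))^m$. Moving the factors $D(f)$ to the second argument gives
$$(\pi(g)\Psi_\lambda,w)=O(\lambda^{-\infty})\quad\text{for }w\in\mathcal H^\infty,\tag{5}$$
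uniformly for $g$ in a compact set.

**LEMMA 4.** *Let $S$ be a finite-dimensional Lie group with a smooth homomorphism to $G$. Let $\zeta$ be a dipole functional of length at most $\nu(\pi)$ which vanishes on the Lie algebra of $S$. Suppose that $\psi\in C_c^\infty(S)$, that $\psi(1)>0$, that $\pi(\psi)$ is selfadjoint, and that $1$ is the only element of $\operatorname{supp}\psi$ fixing $\zeta$. Then $(\pi(\psi)\,\cdot,\cdot)$ is positive definite on an infinite-dimensional subspace.*

PROOF. Let $Y_1,\dots,Y_d$ be a basis of the Lie algebra of $S$, and let $|k|$ be the distance from $k$ to $1$. The stabilizer of $\zeta$ is discrete, so the functionals $\zeta(\{Y_a,\cdot\})$ are independent. By compactness we can choose $Z_1,\dots,Z_p\in\mathfrak g$, $p\ge d$, and $c'>0$ such that
$$\zeta(\{Y_a,Z_b\})=\delta_{ab},\qquad \max_b|\zeta(Z_b-\mathrm{Ad}(k^{-1})Z_b)|\ge c'|k|\quad\text{on }\operatorname{supp}\psi .\tag{6}$$
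Put $g_y=\exp\sum y_bZ_b$ and $h=g_y^{-1}kg_y$. Fix $0<\epsilon<1/(4d+8)$ and set
$$\eta=\lambda^{-1/4},\qquad r=\lambda^\epsilon(\lambda\eta)^{-1}.$$
Take $\chi\in C_c^\infty(\mathbb R^p)$ with $\chi\ge0$ and $\chi(0)>0$. We evaluate
$$I=\int\chi(y/\eta)\big(\pi(\psi)\pi(g_y)\Psi_\lambda,\pi(g_y)\Psi_\lambda\big)dy=\iint\psi(k)\chi(y/\eta)(\pi(h)\Psi_\lambda,\Psi_\lambda)\,dy\,dk .$$

First let $|k|\ge r$. Choose $b$ attaining the maximum in (6), put $\partial=\partial/\partial y_b$, and write $h^{-1}\partial h=|k|f_0(y)$. Since $h=1$ when $k=1$, the function $f_0$ and its $y$-derivatives are bounded in $\mathfrak g$, uniformly in $k$. By (6), $|\zeta(f_0)|\ge c'/2$ for small $y$. For $y$-dependent $f_j\in\mathfrak g$ put
$$F(f_1,\dots,f_m)=\lambda^{-m/2}(\pi(h)A(f_1)\cdots A(f_m)\Psi_\lambda,\Psi_\lambda).$$
This is $O(\lambda^c)$ by (3). Differentiation gives
$$F=\frac{\partial F-\sum_jF(\dots,\partial f_j,\dots)}{i\lambda|k|\zeta(f_0)}-\frac{F(f_0,f_1,\dots,f_m)}{i\lambda^{1/2}\zeta(f_0)}.$$
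Integrate this against an amplitude supported in $|y|=O(\eta)$ whose derivatives of order $j$ are $O(\eta^{-j})$. After integration by parts we obtain integrals of the same kind, each multiplied by $\lambda^{-1/2}$ or by $(\lambda|k|\eta)^{-1}\le\lambda^{-\epsilon}$. By iteration, this range of $k$ contributes $O(\lambda^{-\infty})$ to $I$.

Now let $k=\exp\sum s_aY_a$ with $|k|\le r$. Then $h=\exp f$ with $f=\mathrm{Ad}(g_y^{-1})\sum s_aY_a$, and $\zeta(f)=\sum s_ay_a+O(r\eta^2)$. By (4),
$$(\pi(h)\Psi_\lambda,\Psi_\lambda)=e^{i\lambda\zeta(f)}+O(r\lambda^{1/2+\epsilon})=e^{i\lambda\sum s_ay_a}+O(\lambda^{2\epsilon-1/4}).$$
The domain of integration has volume $O(\lambda^{d\epsilon}\eta^p(\lambda\eta)^{-d})$. Normalize Haar measure to agree with $ds$ at $1$. Fourier inversion and the choice of $\epsilon$ then give
$$I=\eta^p(\lambda\eta)^{-d}\Big((2\pi)^d\psi(1)\int_{\mathbb R^{p-d}}\chi(0,y')\,dy'+o(1)\Big).$$

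Consequently there are vectors $\Phi_\lambda=\pi(g_{y_\lambda})\Psi_\lambda$, with $y_\lambda\to0$, for which $q_\lambda=(\pi(\psi)\Phi_\lambda,\Phi_\lambda)\ge\lambda^{-d-1}$. Each $\pi(\psi)\Phi_\lambda$ is smooth. By (5) we can therefore select a subsequence with
$$|(\pi(\psi)\Phi_i,\Phi_j)|\le4^{-j}\sqrt{q_iq_j}\qquad(i<j).$$
The form is positive definite on its span, by diagonal dominance. ∎

**THEOREM 5.** *Let $\pi$ be a nontrivial smooth unitary representation of $G$. Suppose that the flow of $h\in\mathfrak g$ has a nonconstant orbit of minimal period $T\in(0,\infty]$. Then every closed interval of length $2\pi/T$ meets the essential spectrum of the selfadjoint generator $-iD(h)$. In particular, if $T=\infty$ the spectrum is $\mathbb R$.*

PROOF. Take $x$ on this orbit and let $\zeta$ be the dipole of $X_h(x)$. Then $\zeta(h)=0$, and $\exp(sh)$ moves $\zeta$ for $0<|s|<T$. Given $E_0\in\mathbb R$ and $\delta>\pi/T$, choose $\varphi\in C_c^\infty(-T/2,T/2)$ with $\|\varphi'\|_2<\delta\|\varphi\|_2$. Define $\psi\in C_c^\infty(-T,T)$ by
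$$\int\psi(s)e^{isE}ds=\big(\delta^2-(E-E_0)^2\big)\,|\hat\varphi(E-E_0)|^2 .$$
Then $\psi(0)>0$, and the right side is nonpositive for $|E-E_0|\ge\delta$. Lemma 4 with $S=\mathbb R$ shows that the spectral subspace of $(E_0-\delta,E_0+\delta)$ is infinite-dimensional. Now let $\delta$ decrease to $\pi/T$. ∎

The length is optimal, as the rotation of $S^2$ acting on $L^2(S^2)$ shows. We now return to compact subgroups, and fix a $K$-invariant Riemannian metric.

**LEMMA 6.** *Let $\pi$ be irreducible and nontrivial, with a nonzero finite-dimensional isotypic space $W=P_\tau\mathcal H$. Then $\nu(\pi)=1$ and $K$ is transitive on $M$.*

PROOF. We first show that $\nu(\pi)$ is finite. By the descending chain condition for closed subgroups of $K$, there are three disjoint finite subsets of $M$, each with trivial pointwise stabilizer. Tangent vectors on any one of them give every linear functional on the Lie algebra $\mathfrak k$.

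Consider the linear space of families $(u_i)$ on their union for which $\zeta|_{\mathfrak k}=0$. Any two of the $u_i$ can be prescribed, because one of the three sets avoids both points. A generic family therefore has nonzero and pairwise different lengths. Its dipole functional has trivial stabilizer in $K$. If $\nu(\pi)$ were infinite, Lemma 4 applied to (2) would give $\dim W=\infty$.

Put $N=\nu(\pi)$ and let $\Omega\subset M^N$ be the set of tuples of distinct points. A *box* is a product $B=U_1\times\dots\times U_N$ of disjoint open sets. Let $\mathcal D(B)$ be the span of the products $\prod D(f_i)$ with $f_i\in\mathfrak g(U_i)$. By partitions of unity, each of its elements is a finite sum of elements belonging to arbitrarily small boxes inside $B$.

We claim that
$$\mathcal D(B)\mathcal D(B')=0\tag{7}$$
whenever $B$ and $B'$ have no unordered configuration in common. By subdivision and compactness it suffices to treat small boxes around two different configurations. These contain at least $N+1$ points altogether. Factors at different points commute, so we may put one factor for each point on the right, and the product of these factors is zero.

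Let $\Sigma$ be the set of $x\in\Omega$ such that $\mathcal D(B)W\ne0$ for all boxes $B\ni x$. It is $K$-invariant, and subdivision gives $\mathcal D(B)W=0$ when $B\cap\Sigma=\emptyset$. The spaces $\mathcal D(B)\mathcal H^\infty$ span a nonzero invariant subspace, which is dense. Hence $\Sigma\ne\emptyset$.

For a box $B$ meeting $\Sigma$, the closed span of $\pi(\widetilde K)\mathcal D(B)\mathcal H^\infty$ is $\widetilde K$-invariant and not orthogonal to $W$. It therefore meets $W$ nontrivially. By (7), small boxes on different $K$-orbits of unordered configurations give orthogonal spans. Thus $\Sigma$ is a finite union of $K$-orbits.

Suppose that the orbit of some $x\in\Sigma$ is not open. Choose a Hamiltonian flow $g_s$ whose velocity at $x$ is not tangent to that orbit. For a small box $B\ni x$ and small $s\neq0$ we have $\Sigma\cap g_s\Sigma\cap\overline B=\emptyset$. Subdivide $R\in\mathcal D(B)$ so finely that the boxes meeting $\Sigma$ are disjoint from those meeting $g_s\Sigma$. Then (7) gives
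$$(Rv,R\pi(g_s)v)=0,\qquad v\in W.$$
Letting $s\to0$ we get $Rv=0$, contrary to $x\in\Sigma$.

Hence $\Omega$ contains a compact open orbit. But $\Omega$ is connected, and it is noncompact for $N\ge2$. ∎

**LEMMA 7.** *Let $\pi$ be irreducible with $\nu(\pi)=1$. There is a unique $t\in\mathbb R$ such that the operators $Q(f)=D(f)+it\langle f\rangle$ satisfy*
$$Q(f)Q(h)=0\quad\text{whenever }\operatorname{supp}f\cap\operatorname{supp}h=\emptyset.\tag{8}$$

PROOF. Fix a radius below the injectivity radius, so small that two closed balls of this radius never cover $M$. Call $w=D(h)v$ elementary if $v\in\mathcal H^\infty$ and $h\in\mathfrak g(B)$ for a ball $B$ of smaller radius. Such vectors span the dense invariant subspace $D(\mathfrak g)\mathcal H^\infty$, and arbitrarily small balls suffice for this.

If $f$ is supported in the connected set $M\setminus\overline B$, then $D(f)w$ depends only on $\langle f\rangle$. Write $D(f)w=-i\langle f\rangle Cw$. For two elementary vectors we can use the same $f$, so $(Cw,w')=(w,Cw')$. By density, $C$ extends to a well-defined symmetric operator on their span. It commutes with $G$, so by Schur's lemma it is a real scalar $t$.

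Thus $Q(f)w=0$ if $\operatorname{supp}f$ misses $\overline B$. If $f,h$ have disjoint supports, every sufficiently small ball misses one of them. Hence $Q(f)Q(h)=Q(h)Q(f)$ vanishes on a dense subspace. So does its adjoint, and (8) follows. Conversely, (8) forces $C=t$. ∎

We call $t$ the *level*. For a representation satisfying (8), let $e(U)$ be the projection onto the closed span of $Q(C_c^\infty(U))\mathcal H^\infty$. Then
$$\pi(g)e(U)\pi(g)^{-1}=e(gU),\qquad e(U)e(U')=0\ \text{ if }U\cap U'=\emptyset .$$

## 4. Representations over a coadjoint orbit.

From now on $K$ is transitive. Central Hamiltonians are then constant, so $K$ is semisimple and $\widetilde K$ is compact. The moment map identifies $M$ with a coadjoint orbit of $K$, which is simply connected [11]. Fix $o\in M$. The stabilizers $G_o$ and $\widetilde K_o$ are connected. Let $\mathfrak m$ be the ideal of real functions vanishing at $o$, so that $\mathfrak m^2/\mathfrak m^3=\mathfrak{sp}(2n,\mathbb R)$.

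Taking the value and the quadratic term $f_2$ of a Hamiltonian at $o$ maps $\mathfrak g_o$ onto $\mathbb R\oplus\mathfrak{sp}(2n,\mathbb R)$. This map integrates to a surjection of the universal cover of $G_o$ onto $\mathbb R\times\widetilde{Sp}(2n,\mathbb R)$. Its kernel is connected, because the target is simply connected.

A number $t\in\mathbb R$ and an irreducible unitary representation $\sigma$ of $\widetilde{Sp}(2n,\mathbb R)$ thus define a representation with derivative
$$f\mapsto itf(o)+d\sigma(f_2).\tag{9}$$
We call $(t,\sigma)$ *integral* if this representation descends to $G_o$. It suffices to check this on $\widetilde K_o$, since $\pi_1(\widetilde K_o)=\pi_2(M)$ maps onto $\pi_1(G_o)$.

For an integral pair, let $\pi_{t,\sigma}$ be the induced representation on $L^2$ sections over $M$. The group $G$ acts smoothly on the associated finite-dimensional principal bundle. Hence smooth sections with values in the smooth vectors of $\sigma$ are smooth vectors. In a Darboux chart,
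$$Q(f)=\nabla_{X_f}+itf+d\sigma(f_2),$$
where $\nabla$ has curvature $it\omega$ and $f_2(x)$ is the quadratic Taylor term at $x$. The level is therefore $t$. For $\sigma=1$ we obtain prequantization on a Hermitian line bundle $L_t$. In particular $\pi_{0,1}=\mathbb C\oplus L_0^2(M)$, where $L^2_0$ denotes the functions of mean zero.

**LEMMA 8.** *The representations $\pi_{t,\sigma}$ with $(t,\sigma)\ne(0,1)$, together with $L^2_0(M)$, are irreducible and pairwise inequivalent.*

PROOF. For a smooth section $v$ we have
$$Q(a^2f)v-2Q(af)(av)+Q(f)(a^2v)=f\,d\sigma\big((da)^2\big)v.$$
If $\sigma\ne1$, these sections with $f\in C_c^\infty(U)$ span a dense subspace of the $L^2$ sections over $U$. If $\sigma=1$, then
$$Q(af)v-Q(f)(av)=\nabla_{X_a}(fv).$$
For $t\ne0$ these sections also span a dense subspace, since the commutator of two conjugate coordinate derivatives is $\pm it$.

In both cases $e(U)$ is multiplication by the indicator function of $U$. A nonzero intertwiner preserves the level and the projections $e(U)$. By the imprimitivity theorem for $\widetilde K$ [12], it comes from an operator between the fibres at $o$, and this operator intertwines $G_o$. This proves the assertions about $\pi_{t,\sigma}$.

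If smooth functions $u,u'$ lie in orthogonal invariant subspaces of $L^2_0(M)$, then $\int f\{u,\bar u'\}=(X_fu,u')=0$ for all $f$. However, the differentials at $o$ of the smooth functions in a nonzero closed invariant subspace fill the complexified cotangent space, which is irreducible under $G_o$. So $L^2_0(M)$ is irreducible. It differs from all the others because, for a ball $U$, the function $1_U-\langle1_U\rangle$ is annihilated by $e(U)+e(M\setminus\overline U)$. ∎

The group $G$ also acts on $L_t$-valued one-forms, with
$$Q(f)\alpha=\nabla(\alpha(X_f))+\iota_{X_f}d_\nabla\alpha+itf\alpha.\tag{10}$$
For $M=S^2$ and $t\ne0$, let $\mathcal Z_t=\ker d_\nabla\subset\Omega^1(L_t)$, with the invariant Hermitian form $i\int\alpha\wedge\bar\gamma$.

**LEMMA 9.** *If $\deg L_t=\pm1$, this form is definite. The completion $\mathcal E_\pm$ of $\mathcal Z_t$ is then a smooth irreducible representation containing each of the spins $\frac32,\frac52,\dots$ once and no others. If $|\deg L_t|\ge2$, the form is not semidefinite on any nonzero invariant subspace of $\mathcal Z_t$.*

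PROOF. For $\alpha,\gamma\in\mathcal Z_t$, formula (10) and Stokes' theorem give
$$\int Q(f)\alpha\wedge\bar\gamma=it\int f\,\alpha\wedge\bar\gamma .$$
The values at $o$ of a nonzero invariant subspace fill the fibre. Hence two nonzero invariant subspaces of $\mathcal Z_t$ are never orthogonal.

By Stokes' theorem again, $\mathcal Z_t$ is the orthogonal complement of $\nabla\Gamma(L_t)$, and
$$i\int\nabla u\wedge\overline{\nabla u}=-t\int|u|^2\omega .$$
So $\nabla\Gamma(L_t)$ is definite, say of sign $\varsigma$.

Put $m=|\deg L_t|$. Sections of a line bundle of absolute degree $m$ contain the spins $\frac m2,\frac m2+1,\dots$ once each. The two Hodge summands of $\Omega^1(L_t)$ have absolute degrees $m+2$ and $|m-2|$. They are orthogonal and definite, with opposite signs.

Each spin $j\ge\frac m2+1$ of the right parity occurs in both summands. It therefore occurs once in $\mathcal Z_t$, with sign $-\varsigma$. The spin $\frac m2$ occurs only in the second summand and belongs to $\nabla\Gamma(L_t)$, so that summand has sign $\varsigma$.

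For $m=1$ there are no other spins, and $\mathcal Z_t$ is definite. Its elements are smooth vectors of the completion and include all $K$-finite vectors. The first paragraph then gives irreducibility.

For $m\ge2$ the spin $\frac m2-1$ also occurs. It lies in $\mathcal Z_t$ and has sign $\varsigma$. The closure of a semidefinite invariant subspace must then omit some spin of $\mathcal Z_t$, and so has a nonzero orthogonal complement. By the first paragraph the subspace is zero. ∎

## 5. The classification.

Throughout this section $\pi$ and $W$ are as in Lemma 6, and $t$ is the level. For closed $C\subset M$ put $e[C]=\inf_{U\supset C}e(U)$. Let $\mathcal L$ be the commutant of all the $e[C]$; it is normalized by $\pi(G)$. We distinguish two cases, according to whether the following condition holds.

**(L)** *For every $\epsilon>0$ there are a closed ball $C$ of radius at most $\epsilon$ and an operator $R\in\mathcal L$ with $R=e[C]R$ and $RW\ne0$.*

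**LEMMA 10.** *If* (L) *holds, then $\pi\simeq\pi_{t,\sigma}$ for some $\sigma$.*

PROOF. We first make $C(M)$ act on $\mathcal H$. Call a positive map $\mu:C(M)\to B(\mathcal H)$ *subordinate* if $\mu(\varphi)=e(U)\mu(\varphi)e(U)$ whenever $\operatorname{supp}\varphi\subset U$. Take $R$ as in (L), let $x$ be the centre of $C$, and put
$$a_k=\pi(k)R^*R\,\pi(k)^{-1},\qquad a=\int_Ka_k\,dk,$$
$$\mu_\epsilon(\varphi)=(a+\delta)^{-1/2}\Big(\int_K\varphi(kx)a_k\,dk\Big)(a+\delta)^{-1/2}.$$
These maps are positive contractions. The operator $a$ preserves $W$ and is nonzero there, so we can choose $\delta>0$ with $\mathrm{tr}(P_\tau\mu_\epsilon(1))\ge\frac12$. Since $a\in\mathcal L$, the operator $\mu_\epsilon(\varphi)$ is supported under $e[C']$, where $C'$ is the closed $\epsilon$-neighbourhood of $\operatorname{supp}\varphi$. A weak cluster point as $\epsilon\to0$ is thus a nonzero subordinate map.

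Sum its translates by a countable dense subset of $G$, with positive summable weights. By irreducibility we obtain a subordinate $\mu$ with $\mu(1)$ injective.

A subordinate map sends orthogonal positive functions to orthogonal operators. The structure theorem for such maps of order zero [19] states that $\mu(\varphi)=\mu(1)E(\varphi)$, where $E$ is a $*$-homomorphism commuting with $\mu(1)$. Here $E$ is unital and subordinate. If $E'$ is another such homomorphism, then $\frac12(E+E')$ is unital and subordinate, hence multiplicative. This gives $(E(\varphi)-E'(\varphi))^2=0$ for real $\varphi$. So $E$ is unique, and consequently $G$-covariant.

By the imprimitivity theorem for $\widetilde K$, the space $\mathcal H$ consists of the $L^2$ sections of a homogeneous Hilbert bundle, and $E$ acts by multiplication. Smooth vectors are smooth sections, and their values at $o$ are dense in the fibre $F$. Covariance gives $\|(\pi(g)v)(gx)\|=\|v(x)\|$. Hence
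$$\sigma'(g)v(o)=(\pi(g)v)(o),\qquad g\in G_o,$$
defines a unitary representation on $F$ from which $\pi$ is induced. It is irreducible because $\pi$ is. By Frobenius reciprocity it has a nonzero finite-dimensional $\widetilde K_o$-isotypic space $F_0$.

It remains to exclude higher jets. By subordination, $f\mapsto(Q(f)v)(o)$ is a distribution supported at $o$, so it vanishes on some $\mathfrak m^{r+1}$. The vectors fixed by all the operators $e^{it\langle f\rangle}\sigma'(\exp(f-\langle f\rangle))$, $f\in\mathfrak m^{r+1}$, form an invariant subspace. For some $r$ it is therefore all of $F$. Take the least such $r\ge2$, and suppose that $r\ge3$.

The flows of $\mathfrak m^r$ have derivative $1$ at $o$, so they act trivially on $J=\mathfrak m^r/\mathfrak m^{r+1}$. Thus $\mathfrak m^r$ acts on $F$ through a unitary representation of the vector group $J$. Its spectral measure on $J^*$ is covariant under $G_o$, which acts on $J^*$ through a symmetric power of the standard representation of $Sp(2n,\mathbb R)$. By irreducibility and minimality of $r$, the spectral projection of $\{0\}$ vanishes.

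The $\widetilde K_o$-invariant spectral projections preserve the finite-dimensional space $F_0$. Hence some nonzero $u\in F_0$ has its spectral measure on one $\widetilde K_o$-orbit $\mathcal O\ne\{0\}$. This measure is dominated by the trace of the spectral measure on $F_0$, which is invariant.

For $g\in G_o$ near $1$ we have $(\sigma'(g)u,u)\ne0$, so $g\mathcal O\cap\mathcal O$ has positive invariant measure in $\mathcal O$. Both sets are compact connected analytic submanifolds of the same dimension, so $g\mathcal O=\mathcal O$. But a nontrivial irreducible finite-dimensional representation of $Sp(2n,\mathbb R)$ has no nonzero bounded orbit. Thus $r=2$, and $\sigma'$ has the form (9). ∎

For the second case, let $V\subset\mathcal H^\infty$ be the smallest subspace which contains $W$ and is stable under all $\pi(g)$ and $Q(f)$. Define distributions $\rho(v,w)$ on $M$ by
$$(Q(f)v,w)=\int f\rho(v,w).$$
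For $g\in G$ and real $f$ they satisfy
$$\rho(\pi(g)v,\pi(g)w)=\rho(v,w)\circ g^{-1},\qquad X_f\rho(v,w)=\rho(Q(f)v,w)+\rho(v,Q(f)w).\tag{11}$$

If $w\in W$, then by (1) and (11) all derivatives of $\rho(v,w)$ along $\mathfrak k$ are distributions of one fixed order. Since $K$ is transitive, Sobolev's lemma shows that $v\mapsto\rho(v,w)$ is continuous from $\mathcal H^\infty$ to $C^\infty(M)$. By (11) this remains true for every $w\in V$.

By (8), the map $\Delta_{v,w}:f\mapsto-\rho(Q(f)v,w)$ does not increase supports. By Peetre's theorem [16] it is a differential operator. Moreover,
$$\int\bar f\,\Delta_{v,v}f=\|Q(f)v\|^2,\tag{12}$$
so $\Delta_{v,v}$ has a nonnegative principal symbol.

**LEMMA 11.** *If* (L) *fails, then $\Delta_{v,w}$ has order at most two for all $v,w\in V$, and for all functions $a,f,h$*
$$\sum_{j=0}^3(-1)^j\binom3jQ(a^{3-j}h)Q(a^jf)=0.\tag{13}$$

PROOF. Fix $\epsilon$ for which (L) fails, a closed ball $C$ of radius at most $\epsilon$, and a unit vector $v\in W$. Let real functions $f_j$ supported in $C$ tend to zero in $C^1$. Their flows tend uniformly to the identity.

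If $T$ is a weak cluster point of $e^{Q(f_j)}$, it follows that $T$ and $T^*$ preserve the range of every $e[C']$. So $T\in\mathcal L$. Also $T-1=e[C](T-1)$, and therefore $Tv=v$. Since the operators are unitary,
$$e^{Q(f_j)}v\to v.\tag{14}$$

Let $r=|x-x_0|^2$ in a coordinate ball inside $C$, and let $I=(0,c)$ with $c$ small. The functions $\varphi\circ r$, $\varphi\in C_c^\infty(I)$, Poisson commute. The Bochner–Minlos theorem [4] gives a random real distribution $\xi$ on $I$ such that, for real $\varphi$,
$$(e^{Q(\varphi\circ r)}v,v)=\mathbb E\,e^{i\xi(\varphi)}.$$
By (8), $\xi(\varphi_1)\xi(\varphi_2)=0$ almost surely when the supports are disjoint. Using countably many test functions, we see that $\xi$ is almost surely supported at no more than one point.

For $a\in C_c^\infty(I)$, the functions $\lambda^{-3/2}a(s)e^{i\lambda s}$ tend to zero in $C^1$. By (14), $\lambda^{-3/2}\xi(ae^{i\lambda s})\to0$ in probability. A distribution supported at one point can satisfy this for every $a$ only if its order is at most one. Hence $|\xi(ae^{i\lambda s})|^2$ is almost surely a polynomial in $\lambda$ of degree at most two. So is its expectation $\|Q(a(r)e^{i\lambda r})v\|^2$.

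If $\Delta_{v,v}$ had order greater than two, (12) would force its nonnegative principal symbol to vanish on $dr$. As $C$ and $x_0$ vary, these covectors give all cotangent directions, a contradiction.

Thus $\|Q(f)v\|\le C_v\|f\|_{H^1}$ for $v\in W$, and hence for $v$ in the dense span of $\pi(G)W$. By (12) and polarization, $\Delta_{v,w}$ has order at most two on that span. A differential operator has order at most two exactly when its triple commutator with every function $a$ vanishes. So (13) holds weakly on that span. By density and taking adjoints it holds on $\mathcal H^\infty$. This in turn gives the bound on the order for all $v,w\in V$. ∎

**LEMMA 12.** *If* (L) *fails, then $(t,1)$ is integral. There is a nonzero linear map from $V$ to $\Gamma(L_t)$, or to the $d_\nabla$-closed forms in $\Omega^1(L_t)$, which commutes with $G$, with all $Q(f)$ and with $P_\tau$.*

PROOF. Let $F$ be the quotient of $V$ by the radical of the Hermitian form $b(v,w)=-i\rho(v,w)(o)$. It is nonzero, since $\pi$ is nontrivial. By (11), $G_o$ acts on $F$, and so do the functions with $df(o)=0$. By Lemma 11, $\mathfrak m^3$ acts by zero. So the action is $itf(o)+\kappa(f_2)$, where $\kappa$ is a representation of $\mathfrak{sp}(2n,\mathbb R)$ preserving $b$.

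Let $a\in\mathfrak m$ and $\xi=da(o)$. Taking $h=a$ and $f=1$ in (13) gives
$$3Q(a^2)^2=4Q(a^3)Q(a)-itQ(a^4).$$
Also, $\rho(Q(a^2)v,v)(o)$ is twice the second-order symbol of $\Delta_{v,v}$ at $\xi$. Consequently
$$\kappa(\xi^2)^2=0,\qquad i\,b(\kappa(\xi^2)v,v)\ge0.\tag{15}$$

The Lie algebra has a basis of squares $\xi^2$. By (15) and the Poincaré–Birkhoff–Witt theorem, its enveloping algebra acts through a finite-dimensional quotient. Hence $F$ is a direct sum of finite-dimensional irreducible modules. Different isotypic components are $b$-orthogonal, and each contains an irreducible submodule on which $b$ is nondegenerate.

Let such a submodule have highest weight $(m_1,\dots,m_n)\ne0$, and let $\xi^2$ be the highest root vector. The first relation in (15) gives $m_1=1$. The second gives a definite $\mathfrak{sp}(2n-2,\mathbb R)$-invariant form on the image of $\kappa(\xi^2)$. That subalgebra therefore acts trivially on the image, which contains the highest weight vector. So $m_2=\dots=m_n=0$, and
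$$F=E_0\oplus(T^*_oM\otimes E_1)$$
with multiplicity spaces $E_0,E_1$. The function $b(\pi(g)v,w)$ can be differentiated along smooth paths in $G_o$, so the action of $G_o$ is the integral of this Lie algebra action. In particular $(t,1)$ is integral.

Pairing by $b$ with a vector of $E_0$ or $E_1$ gives a $G_o$-map from $V$ to the fibre of $L_t$ or of $T^*M\otimes L_t$. Translation by $G$ turns it into a map from $V$ to smooth sections. By the continuity of $\rho$, this map commutes with $Q(f)$ and $P_\tau$. It is determined by its restriction to $W$, so $E_0$ and $E_1$ are finite-dimensional. If $E_0\ne0$ we are done.

Suppose that $E_0=0$. An orthogonal basis of $E_1$ gives maps $v\mapsto\alpha_v^j\in\Omega^1(L_t)$ and nonzero real numbers $c_j$ such that
$$(Q(f)v,w)=\sum_jc_j\int f\,\alpha_v^j\wedge\overline{\alpha_w^j}\wedge\omega^{n-1}.$$
We suppress the weighted sum over $j$, and write $\alpha=\alpha_v^j$, $\gamma=\alpha_w^j$, $\beta=d_\nabla\alpha$ and $\delta=d_\nabla\gamma$.

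For real $f,h$ we have $(Q(h)Q(f)v,w)+(Q(f)v,Q(h)w)=0$. Insert (10) and integrate by parts, using the identity
$$n\,\eta\wedge\iota_Y\omega\wedge\omega^{n-1}=\eta(Y)\,\omega^n\tag{16}$$
for one-forms $\eta$. The terms with $\alpha(X_f)\bar\gamma(X_h)$ cancel, and so do those with $t$. There remains
$$\int\Big[h\big(\iota_{X_f}\beta\wedge\bar\gamma-\alpha(X_f)\bar\delta\big)+f\big(\bar\gamma(X_h)\beta+\alpha\wedge\iota_{X_h}\bar\delta\big)\Big]\wedge\omega^{n-1}=0 .$$
This has the form $\int(h\,Yf+f\,Y'h)=0$ for complex vector fields $Y,Y'$, which forces $Y=Y'$. Thus for every $X\in T_oM$,
$$\big(\iota_X\beta\wedge\bar\gamma-\bar\gamma(X)\beta\big)\wedge\omega^{n-1}=\big(\alpha(X)\bar\delta+\alpha\wedge\iota_X\bar\delta\big)\wedge\omega^{n-1}.$$

Apply to $v$ an element of $G_o$ with derivative $-1$. Up to a common phase this preserves $\beta(o)$ and changes the sign of $\alpha(o)$. Both sides therefore vanish. The values $\alpha^j_w(o)$ can be prescribed independently, so the left side vanishes for each $j$ and every covector $\bar\gamma$.

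Take $\bar\gamma=\iota_Y\omega$ with $Y\in T_oM$, and write $\beta\wedge\omega^{n-1}=c\,\omega^n$ at $o$. By (16), $\beta=-nc\,\omega$ there. Hence $c=-nc$ and $\beta(o)=0$. By equivariance, all the forms $\alpha^j_v$ are closed. ∎

We can now state the classification.

**THEOREM 13.** *Let $(M,\omega)$ be a closed connected symplectic manifold and $K\subset\mathrm{Ham}(M)$ a compact connected Lie subgroup. Let $\pi$ be a nontrivial smooth irreducible unitary representation of the universal cover of $\mathrm{Ham}(M)$, in which some $K$-type has finite nonzero multiplicity. Then $M$ is a coadjoint orbit of $K$, and $\pi$ is equivalent to exactly one of the following:*

1. *$\pi_{t,\sigma}$, for an integral pair $(t,\sigma)\ne(0,1)$;*
2. *$L_0^2(M)$;*
3. *$\mathcal E_+$ or $\mathcal E_-$, which occur only for $M=S^2$.*

*All these representations are smooth and irreducible. Those in 2 and 3 are admissible, and $\pi_{t,\sigma}$ is admissible exactly when* (9) *has finite multiplicities under $\widetilde K_o$.*

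PROOF. Lemma 6 gives transitivity, and Lemma 10 deals with the case in which (L) holds. Otherwise let $T$ be the map of Lemma 12.

Suppose that its values are closed one-forms. If $t=0$ they are exact, and taking primitives gives a map to $L^2_0(M)$. If $t\ne0$, then $0=d_\nabla^2\alpha=it\,\omega\wedge\alpha$ forces $n=1$. So in all cases we have a nonzero map $T$ to $L^2(M,L_t)$ or to $\mathcal Z_t$. Denote the invariant form on the target by $[\cdot,\cdot]$.

Since $T$ commutes with $P_\tau$, there is a Hermitian operator $B$ on $W$ with
$$[Tv,Tw]=(v,Bw),\qquad v\in V,\ w\in W.$$
Choose an eigenvector $w$ of $B$ with $Tw\ne0$, and let $c$ be its eigenvalue. Then
$$[T\pi(g)w,T\pi(g')w]=c\,(\pi(g)w,\pi(g')w),\qquad g,g'\in G .$$
The form is therefore semidefinite on the invariant subspace generated by $Tw$. If the target is $\mathcal Z_t$, Lemma 9 gives $\deg L_t=\pm1$. So the target is always definite, $c\ne0$, and a multiple of $T$ embeds $\pi$ in its completion. By Lemmas 8 and 9, $\pi$ is $\pi_{t,1}$, $L^2_0(M)$ or $\mathcal E_\pm$.

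These two lemmas also give irreducibility, and Frobenius reciprocity gives the statements on admissibility. It remains to distinguish $\mathcal E_\pm$ from the other representations. Their levels are nonzero and opposite. On $S^2$, a nontrivial $\sigma$ has infinitely many weights, so $\pi_{t,\sigma}$ has unbounded multiplicities. Finally, for $\deg L_t=\pm1$ the representation $\pi_{t,1}$ contains the spin $\frac12$, and $\mathcal E_\pm$ does not. ∎

**COROLLARY 14.** *For $M=\mathbb{CP}^n$ and $K=PU(n+1)$, the list in Theorem 13 is exactly the set of nontrivial admissible smooth irreducible unitary representations. For $S^2$, those with bounded multiplicities are the prequantizations of nonzero degree, $L_0^2(S^2)$ and $\mathcal E_\pm$.*

PROOF. The isotropy group maps onto the maximal compact subgroup $U(n)$ of $Sp(2n,\mathbb R)$. By Harish-Chandra's theorem [7], every $\sigma$ has finite multiplicities under the preimage of $U(n)$. The statement on $S^2$ follows from the last paragraph of the previous proof. ∎

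## 6. Conclusions.

One finite multiplicity forces a representation of the Hamiltonian group to describe a single particle on a homogeneous phase space. It does not force that particle to have a position operator. Neither $L_0^2(M)$ nor $\mathcal E_\pm$ is induced from a point. On the sphere the classification is fully explicit, since the unitary dual of $\widetilde{SL}(2,\mathbb R)$ is known [17]. In higher dimensions the unitary dual of $\widetilde{Sp}(2n,\mathbb R)$ enters as a parameter set, which we do not determine.

The induced representations are of the kind constructed by Kostant [11], Kirillov [9], and Vershik, Gelfand and Graev [18]. The closest earlier work on the sphere that we know of is the note of Golenishcheva-Kutuzova [5] on representations of functional dimension two. We have not been able to consult its text, and we claim no priority for the individual representations. What is proved here is that the list is complete, with no assumption on functional dimension or on the growth of multiplicities. The algebraic classifications of Chari and Pressley [3], Mathieu [13], and Billig and Futorny [1] concern vector fields on circles and tori and rely on weight gradings. Billig and Nilsson [2] treat vector fields on the sphere, taking a compatible action of functions as part of the data.

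Theorem 5 is related to the absence of positive energy representations for diffeomorphism groups, proved by Janssens and Niestijl [8]. For Hamiltonian groups it excludes semiboundedness and also bounds every gap in the essential spectrum. Unlike the Groenewold–Van Hove theorem for the sphere [6], it needs no irreducibility under a subalgebra of basic observables.

Several ideas in the proofs have earlier sources. Lemma 4 is modelled on the microlocal approach to admissible restrictions of reductive groups [10]. The vectors of Lemma 3 are analogous to the localized vectors of Nelson and Venkatesh [15]. Identity (13) is of the same type as the differentiator identities in [1].

Two questions are left open. We have assumed that smooth vectors are dense, and have not examined whether admissibility implies this. It would also be interesting to find the Hamiltonian modules with finite multiplicities that are not unitary, of which the spaces $\mathcal Z_t$ with $|\deg L_t|\ge2$ are examples.
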